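\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\gsf}{g_{\mathrm{sf}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Gaiotto--Moore--Neitzke formula at every radius]{The Gaiotto--Moore--Neitzke Formula at Every Radius for Parabolic Higgs Bundles on the Four-Punctured Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

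\begin{abstract}
On the moduli space of strongly parabolic $\SL(2,\C)$-Higgs bundles on the four-punctured sphere, Fredrickson, Mazzeo, Swoboda and Weiss proved that the Hitchin metric $g_{L^2}$ approaches the semiflat metric exponentially fast. Along the Hitchin section we replace their estimate by an identity. The holonomies of the associated flat connections solve the integral equation of Gaiotto, Moore and Neitzke, and this solution gives $g_{L^2}$ exactly. If the four parabolic weights lie on the same side of $\frac14$, this holds along the whole section over the regular base, however small the Higgs field.

For arbitrary weights it holds when the Higgs field is large. It identifies the leading coefficient of $g_{L^2}-\gsf$, which depends on the weights and differs from the conjectured value. We also show that the equation does not hold on the entire regular locus.
\end{abstract}

\maketitle

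\section{Introduction}

The hyperk\"ahler metric $g_{L^2}$ on a Hitchin moduli space is defined by solving a nonlinear PDE, and is rarely explicit. Over the regular part of the Hitchin base it has an explicit companion, the semiflat metric $\gsf$. Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} proposed that the difference between the two is encoded in a system of integral equations indexed by BPS states. Their derivation needs the Higgs field to be large. They ask in \cite{GMN2} whether for small Higgs fields the underlying Riemann--Hilbert problem has no solution, or has one which gives the wrong metric. We study this question for strongly parabolic rank two Higgs bundles on the four-punctured sphere, where the BPS rays are dense in the plane.

Rigorous work on the proposal has concentrated on large Higgs fields. Polynomial decay of $g_{L^2}-\gsf$ was proved in \cite{MSWW}, and exponential decay in \cite{DN1,Fre}. For the rank two Hitchin section of a closed surface, Mochizuki \cite{Moc} reached the predicted exponent up to an arbitrarily small loss. The parabolic case is due to Fredrickson, Mazzeo, Swoboda and Weiss \cite{FMSW}. On the four-punctured sphere they obtained the predicted rate, with a leading Bessel term whose coefficient they left undetermined and conjectured to be the BPS index $8$. Holdt \cite{Hol} studied the Riemann--Hilbert problem at large radius for weakly parabolic bundles, and Cao \cite{Cao} treated the exceptional ALG spaces. Away from infinity there are convergent expansions for small weights and small Higgs fields \cite{HHM}, and numerical tests of the integral equation for polynomial Higgs fields \cite{DN2}. Kachru, Tripathy and Zimet \cite{KTZ} wrote out the equation for the present model and compared it perturbatively with a hyperk\"ahler quotient.

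In this model the spectral curve is a flat torus $\C/\Lambda$, and its area $r$ is a radial coordinate on the Hitchin base. A primitive vector $\gamma\in\Lambda$ determines a simple closed curve on the sphere. Let $e^{\pm\ell_\gamma(\zeta)}$ be the eigenvalues of the holonomy of $D_h+\zeta^{-1}\varphi+\zeta\varphi^*$ around it, suitably normalized. We prove that along the Hitchin section the functions $\ell_\gamma$ solve the integral equation (Theorem \ref{thm:GMN}), and that
\[
g_{L^2}=\bigl(1+\cW'(r)\bigr)\gsf,\qquad
\cW(r)=\frac1{4\pi}\sum_{\gamma\ \mathrm{primitive}}|\gamma|\int_{\R_+\gamma}\cosh\theta\,\log F_\gamma(e^{-\ell_\gamma})\,d\theta
\]
(Theorem \ref{thm:metric}). Here $\theta=\log|\zeta|$, and $F_\gamma$ is an explicit rational function depending on the weights $\alpha_j\in(0,\frac12)$. If all $\alpha_j\le\frac14$, or all $\alpha_j\ge\frac14$, these statements hold \emph{for every $r>0$} and every position of the punctures. For arbitrary weights they hold for large $r$. Expanding at infinity shows that the conjectured coefficient $8$ must be replaced by
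\[
4(\cos2\pi\alpha_i\cos2\pi\alpha_j+\cos2\pi\alpha_k\cos2\pi\alpha_l),
\]
where the shortest curve separates the punctures $i,j$ from $k,l$ (Corollary \ref{cor:leading}).

One would like the equation to hold at every point of the regular locus, but this is false. For an open set of weights it holds along the whole of one Hitchin section and fails at points of the other three (Theorem \ref{thm:fail}). We do not determine the exact set on which it holds, and our positive results concern the sections only.

The main new step is to show, with no small parameter available, that the holonomy around $\gamma$ is loxodromic for all $\zeta$ in a sector about $\R_+\gamma$ whose angle is independent of $\gamma$. We compare the harmonic metric with a solution of Liouville's equation on a half-plane, and use this to build an invariant wedge for the Riccati equation. The comparison was suggested by J\o rgensen's theorem \cite{Jor} that a half-plane contained in a hyperbolic plane domain is convex. The other ingredients adapt known ideas: Bowditch's induction on the Farey tree \cite{Bow,MPT}, the corners of the length function at rational slopes found by McShane and Rivin \cite{MR}, and the extraction of the energy from a WKB expansion as in \cite{AMSV}.

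In \S2 we set up the sections, their trace functions and the integral equation. Asymptotic estimates for the traces are in \S3, and the comparison argument is in \S4. We derive the integral equation in \S5 and the formula for the metric in \S6. The counterexample is in \S7. Precise statements appear at the start of the sections in which they are proved.

\section{Background}

\subsection{The Hitchin sections}
We use the conventions of \cite[\S8]{FMSW}. Let $D=\{z_1,\dots,z_4\}=\{0,1,p_0,\infty\}$, with weights $(\alpha_j,1-\alpha_j)$ at $z_j$, where $0<\alpha_j<\frac12$. The bundles have degree $-4$, and
\[
\det\varphi=\frac{B\,dz^2}{z(z-1)(z-p_0)},\qquad B\in\C .
\]
The regular locus is $\cM'=\{B\ne0\}$. Its points are stable for all weights, so no genericity assumption is needed.

Let $T\subset D$ have even cardinality. Put $\mathcal E=L_1\oplus L_2$, where $\deg L_1=-1-|T|/2$. Let $\varphi$ be off-diagonal, with entries given by isomorphisms $L_2\to L_1\otimes K(T)$ and $L_1\to L_2\otimes K(D\setminus T)$. There is one such Higgs bundle for each $B\neq0$, and they form a holomorphic section $S_T=S_{D\setminus T}$ of $\cM'\to\C^\times$. We call these four sections the \emph{Hitchin sections}. The one used in \cite{FMSW} is $S_\emptyset$. The \emph{charges} of $S_T$ are
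\[
c_j=1-4\alpha_j\quad(z_j\notin T),\qquad c_j=4\alpha_j-1\quad(z_j\in T),
\]
so $|c_j|<1$. We say that they \emph{have the same sign} if all $c_j\ge0$ or all $c_j\le0$. For $S_\emptyset$ this means that the weights lie on the same side of $\frac14$. One of the four sections has this property if and only if $\prod_j\cos2\pi\alpha_j\ge0$. From now on $S$ is a fixed Hitchin section.

Write the spectral curve as $\Sigma=\C/\Lambda$, with $dw^2=-\det\varphi$ and covering involution $w\mapsto-w$. The punctures lift to the four classes $p_1,\dots,p_4$ of $P=\frac12\Lambda$, and we write $c_p=c_j$ if $p\equiv p_j$. Let $r$ be the area of $\Sigma$, a constant multiple of $|B|$. Let $\Gamma$ be the set of primitive vectors of $\Lambda$, let $M$ be the length of the shortest one, and put $\IP{\gamma,\eta}=\im(\bar\gamma\eta)/r\in\Z$. Multiplying $\varphi$ by $t$ multiplies $\Lambda$ by $t$.

\subsection{Hitchin's equation on a section}
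On $\C\setminus P$ choose local frames $e_1,e_2$ of $L_1,L_2$ which $\varphi/dw$ interchanges. For a diagonal metric put $e^\psi=|e_1|/|e_2|$. If $z_j\notin T$ and the metric has the prescribed growth, then in a local coordinate $z=(w-p_j)^2$ we have $e^\psi\asymp|z|^{2\alpha_j-1}|z|^{1/2}=|w-p_j|^{-c_j}$. If $z_j\in T$, the roles of $L_1$ and $L_2$ are exchanged. Hitchin's equation becomes
\begin{equation}\label{eq:SG}
\Delta\psi=8\sinh2\psi-2\pi\sum_{p\in P}c_p\delta_p,\qquad \Delta=\partial_x^2+\partial_y^2,\quad w=x+iy .
\end{equation}
In the corresponding unitary frame, with $\sigma_3=\mathrm{diag}(1,-1)$, the associated flat $\SL(2,\C)$ connections are
\begin{equation}\label{eq:conn}
\nabla_\zeta=d+\tfrac12(\partial\psi-\bar\partial\psi)\sigma_3
+\zeta^{-1}\begin{pmatrix}0&e^{\psi}\\ e^{-\psi}&0\end{pmatrix}dw
+\zeta\begin{pmatrix}0&e^{-\psi}\\ e^{\psi}&0\end{pmatrix}d\bar w,\qquad \zeta\in\C^\times.
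\end{equation}
Replacing $\Lambda$ by $t\Lambda$, $t>0$, is equivalent to keeping $\Lambda$ and replacing $8$ by $8t^2$ in \eqref{eq:SG} and $\zeta^{\pm1}$ by $t\zeta^{\pm1}$ in \eqref{eq:conn}. Rotating $w$ and $\zeta$ by the same angle leaves both formulas unchanged.

\begin{lem}\label{lem:psi}
Equation \eqref{eq:SG} has a unique $\Lambda$-periodic solution for which $\psi+c_p\log|w-p|$ is continuous at each $p\in P$. It is even, and depends real-analytically on $t$ and continuously on the charges. Moreover
\begin{equation}\label{eq:psibounds}
\lim_{w\to p}|w-p|\,\bigl|\nabla(\psi+c_p\log|w-p|)\bigr|=0,\qquad |\psi|\le\sum_{p\in P}|c_p|K_0(4|w-p|).
\end{equation}
\end{lem}

\begin{proof}
Let $G$ have mean zero on $\Sigma$ and satisfy $\Delta G=-2\pi\sum_jc_j(\delta_{p_j}-1/r)$. Put $\psi=G+v$, where $v\in H^1(\Sigma)$ minimizes the strictly convex coercive functional
\begin{equation}\label{eq:functional}
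\int_\Sigma\tfrac12|\nabla v|^2+4t^2\cosh(2G+2v)-\tfrac{2\pi}r\Bigl(\sum c_j\Bigr)v .
\end{equation}
Since $|c_j|<1$, the function $e^{2|G|}$ lies in a Lebesgue space with exponent greater than $1$. The Moser--Trudinger inequality then gives $v\in W^{2,s}\subset C^0$ for some $s>1$. The linearized equation is invertible from $W^{2,s}$ to $L^s$, so the implicit function theorem gives the dependence on parameters. The limit in \eqref{eq:psibounds} follows from the interior gradient estimate on discs of radius $\frac12|w-p|$. The sum of Bessel functions is a supersolution of \eqref{eq:SG}, and its negative is a subsolution. The maximum principle gives the bound and uniqueness, and hence evenness.
\end{proof}

This solution defines an adapted harmonic metric. By Simpson's uniqueness theorem \cite{Sim}, it is the one used to define $g_{L^2}$.

\subsection{Trace functions}
For $\gamma\in\Gamma$, let $x_\gamma(\zeta)$ be the trace of the parallel transport of $\nabla_\zeta$ from $w$ to $w+\gamma$, along a line which misses $P$. All such lines project to the same simple closed curve on the sphere, up to isotopy, so the choice does not matter. Conjugating \eqref{eq:conn} by $\sigma_3$, and by the matrix which swaps the basis vectors, shows that
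\begin{equation}\label{eq:sym}
x_{-\gamma}(\zeta)=x_\gamma(\zeta)=x_\gamma(-\zeta),\qquad x_\gamma(1/\bar\zeta)=\overline{x_\gamma(\zeta)},
\end{equation}
and that $x_\gamma$ is unchanged if all charges change sign.

The vector $\gamma$ splits the punctures into pairs $\{i,j\}$ and $\{k,l\}$, with $p_i-p_j\equiv p_k-p_l\equiv\gamma/2$. Set
\[
a_j=2\sin\frac{\pi c_j}2,\qquad A_\gamma=a_ia_j+a_ka_l,\qquad E=4-\sum a_j^2-\prod a_j .
\]
For $S_\emptyset$ we have $a_j=2\cos2\pi\alpha_j$. Define also
\begin{gather*}
F_\gamma(X)=\frac{f_{ij}(X)f_{kl}(X)}{(1-X^2)^4},\\
f_{ij}(X)=\Bigl(1-2X\cos\tfrac{\pi(c_i+c_j)}2+X^2\Bigr)\Bigl(1+2X\cos\tfrac{\pi(c_i-c_j)}2+X^2\Bigr).
\end{gather*}
The zeros and poles of $F_\gamma$ lie on the unit circle. For $|X|<1$ we put $\log F_\gamma(X)=\sum_{n\ge1}b_{\gamma,n}X^n$. Then $b_{\gamma,1}=A_\gamma$ and $|b_{\gamma,n}|\le16/n$.

\begin{lem}\label{lem:fricke}
Let $\alpha,\beta$ be a basis of $\Lambda$. Then $x_{\alpha+\beta}$ and $x_{\alpha-\beta}$ are the two roots $z$ of
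\begin{equation}\label{eq:cubic}
z^2-(x_\alpha x_\beta-A_{\alpha+\beta})z+x_\alpha^2+x_\beta^2+A_\alpha x_\alpha+A_\beta x_\beta-E=0 .
\end{equation}
If $x_\alpha=2\cosh\ell$ with $\re\ell>0$, then for $j\in\Z$
\begin{equation}\label{eq:twist}
x_{\beta+j\alpha}=Q_+e^{j\ell}+Q_-e^{-j\ell}+y_j,\qquad y_{j+2}=y_j,\qquad Q_+Q_-=F_\alpha(e^{-\ell}).
\end{equation}
\end{lem}

\begin{proof}
The connection is invariant under each reflection $w\mapsto2p-w$, $p\in P$, combined with the matrix $-i\sigma_3$ of order four. Use the homomorphism $\pi_1(\mathbb{CP}^1\setminus D)\to\Z/4$ which sends each positive peripheral loop to $1$ to descend $\nabla_\zeta$ to the sphere. The holonomy around $z_j$ is then transport along a half-circle about $p_j$, followed by $-i\sigma_3$. As the half-circle shrinks, the transport tends to $\exp(i\pi c_j\sigma_3/2)$, by \eqref{eq:psibounds} and $|c_j|<1$. So this holonomy has trace $a_j$. The curve determined by $\gamma$ encloses two punctures, so its holonomy has trace $-x_\gamma$. With these values, \eqref{eq:cubic} is Fricke's classical relation for the four-punctured sphere, see \cite{BG}.

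Write $x=x_\alpha$, $A'=A_\beta$ and $A''=A_{\alpha+\beta}$. Summing the roots of \eqref{eq:cubic} gives
\[
x_{\beta+(j+1)\alpha}+x_{\beta+(j-1)\alpha}=x\,x_{\beta+j\alpha}-A_{\beta+(j+1)\alpha}.
\]
This recursion has the $2$-periodic solution $y_0=(xA''+2A')/(x^2-4)$, $y_1=(xA'+2A'')/(x^2-4)$, which gives the expansion in \eqref{eq:twist}. Substituting it in \eqref{eq:cubic} yields
\begin{align*}
(x^2-4)^2Q_+Q_-&=(x^2+A_\alpha x-E)(x^2-4)+xA'A''+A'^2+A''^2\\
&=(x^2+a_ia_jx+a_i^2+a_j^2-4)(x^2+a_ka_lx+a_k^2+a_l^2-4),
\end{align*}
where $\{i,j\},\{k,l\}$ now denote the pairs determined by $\alpha$. With $X=e^{-\ell}$, the last two factors are $X^{-2}f_{ij}(X)$ and $X^{-2}f_{kl}(X)$, and $x^2-4=X^{-2}(1-X^2)^2$.
\end{proof}

\subsection{The equation of Gaiotto, Moore and Neitzke}
Throughout, $\theta=\log|\zeta|$ and $\theta'=\log|\zeta'|$. The unknowns are continuous functions $\ell_\gamma$ on the rays $\R_+\gamma$, $\gamma\in\Gamma$, with $\re\ell_\gamma\ge\delta|\gamma|\cosh\theta$ for some $\delta>0$. The equation is
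\begin{equation}\label{eq:GMN}
\ell_\eta(\zeta)=\frac\eta\zeta+\bar\eta\zeta+\frac1{2\pi i}\sum_{\gamma\in\Gamma\setminus\{\pm\eta\}}\IP{\gamma,\eta}\int_{\R_+\gamma}\log F_\gamma\bigl(e^{-\ell_\gamma(\zeta')}\bigr)\frac{\zeta\,d\zeta'}{\zeta'^2-\zeta^2},\qquad\zeta\in\R_+\eta .
\end{equation}
This is the equation of \cite{GMN1} on a Hitchin section, with the contributions of opposite rays combined, cf.\ \cite{KTZ}. The numerator of $F_\gamma$ represents eight states of charge $\gamma$, weighted by flavor phases. The denominator represents the index $-2$ at charge $2\gamma$. Since $|\sinh(s+i\phi)|\ge|\sin\phi|$,
\begin{equation}\label{eq:kernel}
\Bigl|\IP{\gamma,\eta}\frac{\zeta\,d\zeta'}{\zeta'^2-\zeta^2}\Bigr|\le\frac{|\gamma||\eta|}{2r}\,d\theta' ,
\end{equation}
so the right side of \eqref{eq:GMN} converges absolutely. We say that \emph{the equation holds} at a point of $S$ if it has a solution with $2\cosh\ell_\gamma=x_\gamma$ on $\R_+\gamma$ for all $\gamma$.

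Let $V_\gamma(\eps)=\{\zeta:|\arg(\zeta/\gamma)|\le\eps\}$. We call a point of $S$ \emph{loxodromic} if there is an $\eps>0$ such that
\[
x_\gamma(\zeta)\notin[-2,2]\qquad\text{for all }\gamma\in\Gamma\text{ and }\zeta\in V_\gamma(\eps).
\]

\section{Asymptotics of the holonomy}

We first estimate the traces when $|\theta|$ or $r$ is large. The charges are arbitrary in this section.

\subsection{A single curve}
By \eqref{eq:SG}, the form
\[
\Theta=\tfrac12\psi_w^2\,dw+(\cosh2\psi-1)\,d\bar w
\]
is closed on $\C\setminus P$. It changes sign under reflection in any $p\in P$, so its period around $p$ vanishes. Its periods on $\Sigma$ therefore have the form $\Pi_\gamma=\Pi'\gamma+\Pi''\bar\gamma$.

\begin{lem}\label{lem:WKB}
Suppose that $|\sinh2\psi|+|\psi_w|\le N$ on some line parallel to $\gamma$ which misses $P$, where $N>0$. For $\zeta\in V_\gamma(\pi/3)$ with $|\zeta|\le\min(1,1/(4N))$, there is a holomorphic function $\ell_\gamma$ with $\re\ell_\gamma>0$, $x_\gamma=2\cosh\ell_\gamma$ and
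\[
|\ell_\gamma-\gamma/\zeta-\bar\gamma\zeta|\le3N^2|\gamma||\zeta| .
\]
As $\zeta\to0$ in this sector, $\ell_\gamma=\gamma/\zeta+(\bar\gamma+\Pi_\gamma)\zeta+O(\zeta^2)$.
\end{lem}

\begin{proof}
Rotate so that $\gamma>0$. For a parallel section $(s_1,s_2)$ put $U_\pm=e^{-\psi/2}s_1\mp e^{\psi/2}s_2$. Along the line,
\[
U_+'=\lambda U_++\beta_+U_-,\qquad U_-'=-\lambda U_-+\beta_-U_+,
\]
where $\lambda=\zeta^{-1}+\zeta\cosh2\psi$ and $\beta_\pm=\pm\zeta\sinh2\psi-\psi_w$. The ratio $\varrho=U_-/U_+$ satisfies
\[
\varrho'=-2\lambda\varrho+\beta_--\beta_+\varrho^2 .
\]
Since $\re\lambda\ge1/(2|\zeta|)$ and $|\beta_\pm|\le N$, the flow points strictly into the disc $|\varrho|\le2N|\zeta|$. Hence there is a unique periodic solution in this disc, and it is holomorphic in $\zeta$. Define $\ell_\gamma=\int_0^\gamma(\lambda+\beta_+\varrho)\,dx$. Then $e^{\ell_\gamma}$ is an eigenvalue of the transport and $\re\ell_\gamma>0$. The bound follows from $\cosh2\psi-1\le N^2$.

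Finally, $\tilde\varrho=\varrho+\frac12\zeta\psi_w$ is periodic and satisfies $\tilde\varrho'=-2\lambda\tilde\varrho+O(\zeta)$. Thus $\tilde\varrho=O(\zeta^2)$, which gives the expansion.
\end{proof}

\subsection{All curves}
Let $\Gamma_R$ consist of the primitive vectors of length at most $R$, listed counterclockwise as $\gamma_1,\gamma_2,\dots$. The angles between consecutive vectors tend to $0$ as $R\to\infty$. For large $R$, the triangle with vertices $0,\gamma_k,\gamma_{k+1}$ contains no other lattice point. Hence
\begin{equation}\label{eq:fan}
\IP{\gamma_k,\gamma_{k+1}}=1,\qquad|\gamma_k+\gamma_{k+1}|>R .
\end{equation}

\begin{lem}\label{lem:growth}
There is a $\theta_0\ge0$ such that
\[
\log|x_\gamma(\zeta)/2|\ge\tfrac12|\gamma|\cosh\theta\qquad\text{for all }\gamma\in\Gamma,\ \zeta\in V_\gamma(\pi/4),\ |\theta|\ge\theta_0 .
\]
For large $r$ we may take $\theta_0=0$. In particular, points of $S$ with $r$ large are loxodromic.
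\end{lem}

\begin{proof}
Call a basis $(\alpha,\beta)$ \emph{good} at $\zeta$ if $|x_\alpha|,|x_\beta|\ge8$ and $|x_{\alpha+\beta}|\ge\frac12|x_\alpha x_\beta|$. We have $x_{2\alpha+\beta}=x_\alpha x_{\alpha+\beta}-x_\beta-A_\beta$ and $|A_\beta|\le8$. So if $(\alpha,\beta)$ is good, then $(\alpha,\alpha+\beta)$ is good, and likewise $(\alpha+\beta,\beta)$. By induction, for coprime $m,n\ge0$,
\begin{equation}\label{eq:super}
\log|x_{m\alpha+n\beta}/2|\ge m\log|x_\alpha/2|+n\log|x_\beta/2| .
\end{equation}

By \eqref{eq:sym} we may assume $|\zeta|\le1$. Fix a set $\Gamma_R$ with angles at most $\pi/12$, and write $\gamma=m\alpha+n\beta$ with $\alpha,\beta$ consecutive in $\Gamma_R$ and $m,n\geq0$. If $\zeta\in V_\gamma(\pi/4)$, then $\zeta$ is within $\pi/3$ of $\alpha$, $\beta$ and $\alpha+\beta$. Apply Lemma \ref{lem:WKB} to these finitely many vectors. For $|\theta|$ large, the errors are less than $1/100$ and $|\alpha|\cosh\theta,|\beta|\cosh\theta\ge10$. Then $(\alpha,\beta)$ is good and the asserted bound holds for $\alpha$ and $\beta$. It holds for $\gamma$ by \eqref{eq:super}.

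If $\Lambda$ and $\Gamma_R$ are dilated by $t$, we can use lines at distance comparable to $t$ from $P$. By \eqref{eq:psibounds} and interior estimates, $N$ decays exponentially in $t$. For large $t$ the same inequalities therefore hold for all $|\zeta|\le1$.
\end{proof}

\section{Loxodromic holonomy at every radius}

\begin{prop}\label{prop:lox}
If the charges of $S$ have the same sign, then every point of $S$ is loxodromic.
\end{prop}

We may assume that all $c_j\ge0$. Fix $\gamma\in\Gamma$, and rotate and translate $w$ so that $\gamma>0$ and the real axis misses $P$. In this section constants may depend on $\Lambda$ and the charges, but not on $\gamma$ or on the choice of line. Since $e^\psi\le C\operatorname{dist}(w,P)^{-\max c_j}$ and $\max c_j<1$,
\begin{equation}\label{eq:speed}
\int_x^{x+1}2e^{\psi(s,0)}\,ds\le C_0\qquad\text{for all }x .
\end{equation}

\subsection{Comparison with Liouville's equation}

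\begin{lem}\label{lem:liouville}
There is a smooth $\gamma$-periodic function $u$ on $\{y\ge0\}$ such that
\[
\Delta u=4e^{2u},\qquad u(x,0)=\psi(x,0),\qquad e^u+|\nabla u|\to0\ \text{ as }y\to\infty .
\]
The function $\kappa(x)=-u_y(x,0)$ satisfies $\kappa>|\psi_y(x,0)|$, and $\int_x^{x+1}\kappa\ge\kappa_0$ for a constant $\kappa_0>0$.
\end{lem}

\begin{proof}
The functions $-\log(2y+b)$, $b>0$, solve the equation. They lie below the boundary data when $b$ is large and above it when $b$ is small. The method of sub- and supersolutions gives a periodic solution $u$ between two of them. Then $u+\log2y$ and its Laplacian tend to $0$ as $y\to\infty$, so $\nabla u\to0$.

Let $d=\psi-u$. It vanishes on the real axis. It tends to $+\infty$ as $y\to\infty$ and at each $p$ with $c_p>0$. Elsewhere it is smooth, and
\[
\Delta d=4e^{2\psi}(1-e^{-2d})-4e^{-2\psi}.
\]
The right side is negative where $d\le0$, so $d$ has no negative minimum. Thus $d\ge0$. This is the only place where the sign of the charges is used.

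Suppose that $(x,0)$ is at distance at least $3\rho$ from $P$. On the disc of radius $\rho$ centered at $w_*=x+i\rho$ we have $\Delta d\le Kd-k$, where $K,k>0$ depend only on $\rho$ and the fixed data. The maximum principle gives $d\ge\nu(\rho^2-|w-w_*|^2)$ on this disc, with $\nu=k/(4+K\rho^2)$. Hence $\psi_y+\kappa=d_y\ge2\nu\rho$ at $(x,0)$.

The function $\psi(x,-y)$ has the same boundary values, and also solves \eqref{eq:SG} with nonnegative charges. The same argument, with the same $u$, gives $-\psi_y+\kappa\ge2\nu\rho$. Every point of the axis is covered by some $\rho$, so $\kappa>|\psi_y|$. For a fixed small $\rho$, at least half of every unit segment in the plane is at distance at least $3\rho$ from $P$. This gives $\kappa_0$.
\end{proof}

\begin{lem}\label{lem:barrier}
There are a constant $\eps>0$ and a $\gamma$-periodic function $\omega$ on the real axis such that
\begin{equation}\label{eq:barrier}
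\omega'=\kappa-2e^\psi\sin\omega,\qquad3\eps\le\omega\le\pi-3\eps .
\end{equation}
\end{lem}

\begin{proof}
Consider, on the half-plane, the system
\[
\omega_x=-u_y-2e^u\sin\omega,\qquad\omega_y=u_x-2e^u\cos\omega .
\]
Its compatibility condition is exactly $\Delta u=4e^{2u}$. Solving the first equation over one period at height $y$ defines a diffeomorphism of $\R$ which commutes with translation by $2\pi$. By compatibility these maps are conjugate to one another by maps of the same kind, so their translation number is independent of $y$. It is at most $\gamma\sup_x(|u_y|+2e^u)$ in absolute value, and this tends to $0$ as $y\to\infty$. So the translation number vanishes, and the map at $y=0$ has a fixed point. This gives a periodic real solution $\omega$ of the equation in \eqref{eq:barrier}.

Whenever $\sin\omega=0$ we have $\omega'=\kappa>0$. A periodic function cannot cross a level in only one direction, so $\sin\omega$ never vanishes. Integrating over a period shows that it is positive. We may thus assume $0<\omega<\pi$.

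Now $\omega'\ge\kappa-2e^\psi\omega$. Integrating over $[x-1,x]$ and using \eqref{eq:speed} gives $\omega(x)\ge\kappa_0e^{-C_0}$. Similarly $\omega'\ge\kappa-2e^\psi(\pi-\omega)$, and integrating over $[x,x+1]$ gives $\pi-\omega(x)\ge\kappa_0e^{-C_0}$.
\end{proof}

Geometrically, $4e^{2u}|dw|^2$ is a hyperbolic metric on a half-cylinder with convex boundary, and $\omega$ is the angle between the boundary and the geodesic to the cusp.

\subsection{Proof of Proposition \ref{prop:lox}}
Let $\zeta=e^{\theta+i\phi}$, with $\theta$ arbitrary and $|\phi|\le\eps$. For a parallel section along the real axis, $m=-s_1/s_2\in\mathbb{CP}^1$ satisfies
\[
m'=i\psi_ym+\mu_+-\mu_-m^2,\qquad\mu_\pm=\zeta^{-1}e^{\pm\psi}+\zeta e^{\mp\psi}.
\]
Writing $me^{i\phi}=e^{\xi+i\chi}$, we obtain
\begin{equation}\label{eq:chi}
\chi'=\psi_y-2e^\psi\cosh(\xi+\theta)\sin\chi-2e^{-\psi}\cosh(\xi-\theta)\sin(\chi-2\phi).
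\end{equation}
Consider the moving wedge $W_x=\{m\ne0,\infty:|\chi|<\omega(x)\}$. Both $\sin\omega$ and $\sin(\omega\pm2\phi)$ are positive. So \eqref{eq:chi} and \eqref{eq:barrier} give
\[
\chi'<\kappa-2e^\psi\sin\omega=\omega'\quad\text{at }\chi=\omega,\qquad
\chi'>-\kappa+2e^\psi\sin\omega=-\omega'\quad\text{at }\chi=-\omega .
\]
At the vertex $m=0$, the velocity of $me^{i\phi}$ is $e^{\psi-\theta}+e^{\theta-\psi+2i\phi}$. At the vertex $m=\infty$, the velocity of $(me^{i\phi})^{-1}$ is $e^{\psi+\theta}+e^{-\psi-\theta-2i\phi}$. Both have argument at most $2\eps$ in absolute value. Since $3\eps\le\omega\le\pi-3\eps$, every trajectory which meets the boundary of the wedge crosses it from outside to inside.

The holonomy therefore maps the closure of the Jordan domain $W_0\subset\mathbb{CP}^1$ into $W_0$. By the Schwarz lemma it has an attracting fixed point. Its eigenvalues then have different moduli, so $x_\gamma(\zeta)\notin[-2,2]$. The constant $\eps$ does not depend on $\gamma$. \qed

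\section{The integral equation}

Let $r_0\ge0$ be the smallest number such that all points of $S$ with $r>r_0$ are loxodromic. It is finite by Lemma \ref{lem:growth}, and it is zero under the hypothesis of Proposition \ref{prop:lox}.

\begin{thm}\label{thm:GMN}
Equation \eqref{eq:GMN} holds at every point of $S$ with $r>r_0$. In particular, it holds on all of $S$ if the charges have the same sign. The solution is real-analytic in $r\in(r_0,\infty)$. For large $r$ it is the limit of the Picard iteration which starts from $\gamma/\zeta+\bar\gamma\zeta$.
\end{thm}

Thus the integral equation determines the solution for all $r>r_0$, by iteration and analytic continuation. We do not claim that it has no other solutions.

Fix a point with $r>r_0$, and take $\eps\le\pi/4$ in the definition of loxodromic. The map $2\cosh$ from the right half-plane to $\C\setminus[-2,2]$ is a covering. So the function $\ell_\gamma$ of Lemma \ref{lem:WKB} extends holomorphically to $V_\gamma(\eps)$, with positive real part. We will show that these functions solve \eqref{eq:GMN}.

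\subsection{Near additivity}

\begin{lem}\label{lem:ell}
We have $\ell_{-\gamma}(-\zeta)=\ell_\gamma(\zeta)$ and $\ell_\gamma(1/\bar\zeta)=\overline{\ell_\gamma(\zeta)}$. After halving $\eps$, there is a $\delta>0$ such that $\re\ell_\gamma\ge\delta|\gamma|\cosh\theta$ on $V_\gamma(\eps)$ for all $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
The first identity follows from \eqref{eq:sym} and the normalization at $\zeta=0$. On the unit circle $x_\gamma$ is real, so $\im\ell_\gamma\in\pi\Z$ there. Dilate $\Lambda$ by $t\ge1$. The number $\im\ell_\gamma(\gamma/|\gamma|)$ varies continuously, because all the dilated points are loxodromic. It tends to $0$ as $t\to\infty$, by Lemma \ref{lem:WKB} and \eqref{eq:psibounds}. So it vanishes, and Schwarz reflection gives the second identity.

For $|\theta|\ge\theta_0$ the lower bound follows from Lemma \ref{lem:growth}, since $\re\ell_\gamma\ge\log|x_\gamma/2|$. For $|\theta|\le\theta_0$, apply Harnack's inequality to the positive harmonic function $\re\ell_\gamma$. In the variable $\log(\zeta|\gamma|/\gamma)$ its domain is a strip independent of $\gamma$, so the Harnack constant is independent of $\gamma$ too.
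\end{proof}

\begin{lem}\label{lem:add}
Let $\alpha,\beta$ be a basis making an angle at most $\eps$, with $|\alpha+\beta|$ sufficiently large. On the closed sector spanned by $\alpha$ and $\beta$,
\[
|\ell_{\alpha+\beta}-\ell_\alpha-\ell_\beta|\le Ce^{-\delta|\alpha+\beta|\cosh\theta},
\]
where $C$ is independent of the basis.
\end{lem}

\begin{proof}
Put $X=e^{-\ell_\alpha}$, $Y=e^{-\ell_\beta}$, $Z=XYx_{\alpha+\beta}$ and $\sigma=e^{-\delta|\alpha+\beta|\cosh\theta}$. Then $|XY|\le\sigma$ and $|X|,|Y|\le e^{-\delta M}<1$. Multiplying \eqref{eq:cubic} by $X^2Y^2$ gives a monic quadratic equation for $Z$ with bounded coefficients. It has the form
\[
(Z-1)(Z-X^2-Y^2)=O(\sigma).
\]
Since $|X^2+Y^2|\le e^{-2\delta M}+\sigma$, at each point either $|Z-1|\le C\sigma$ or $|Z|\le e^{-2\delta M}+C\sigma$. For $|\alpha+\beta|$ large these two alternatives are uniformly separated, so the same one holds throughout the sector.

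Let $\Delta_0=\ell_{\alpha+\beta}-\ell_\alpha-\ell_\beta$. Then $Z=e^{\Delta_0}(1+e^{-2\ell_{\alpha+\beta}})$, and $\Delta_0\to0$ as $\zeta\to0$ by Lemma \ref{lem:WKB}. So the first alternative holds, and $e^{\Delta_0}=1+O(\sigma)$. By continuity, $\Delta_0=O(\sigma)$.
\end{proof}

\subsection{A finite Riemann--Hilbert problem}
Take $R$ so large that the angles of $\Gamma_R$ are at most $\eps$ and Lemma \ref{lem:add} applies to vectors longer than $R$. By \eqref{eq:fan}, $\gamma_{k-1}+\gamma_{k+1}=n_k\gamma_k$ for an integer $n_k$. On $\R_+\gamma_k$ put
\[
J_k=\ell_{\gamma_{k-1}}+\ell_{\gamma_{k+1}}-n_k\ell_{\gamma_k}.
\]

\begin{lem}\label{lem:jump}
We have $|J_k-\log F_{\gamma_k}(e^{-\ell_{\gamma_k}})|\le Ce^{-\delta R\cosh\theta}$, with $C$ independent of $k$ and $R$.
\end{lem}

\begin{proof}
Write $\alpha=\gamma_k$, $\beta_\pm=\gamma_{k\pm1}$ and $n=n_k$. For $j\ge0$ let
\[
J^{(j)}=\ell_{\beta_++j\alpha}+\ell_{\beta_-+j\alpha}-(n+2j)\ell_\alpha,
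\]
so that $J^{(0)}=J_k$. We have $|\beta_\pm+(j+1)\alpha|\ge R+jM/2$. Lemma \ref{lem:add}, applied to the bases $(\alpha,\beta_\pm+j\alpha)$, gives
\[
|J^{(j+1)}-J^{(j)}|\le Ce^{-\delta(R+jM/2)\cosh\theta}.
\]
Hence $J^{(j)}$ converges uniformly to a function $J$ with $|J-J_k|\le Ce^{-\delta R\cosh\theta}$.

Apply \eqref{eq:twist} with $\beta=\beta_+$. Since $x_{\beta_-+j\alpha}=x_{\beta_+-(n+j)\alpha}$, as $j\to\infty$
\[
e^{-j\ell_\alpha}x_{\beta_++j\alpha}\to Q_+,\qquad e^{-(n+j)\ell_\alpha}x_{\beta_-+j\alpha}\to Q_- .
\]
Also $x_\gamma e^{-\ell_\gamma}\to1$ along both sequences, by Lemma \ref{lem:ell}. Thus $e^J=F_\alpha(e^{-\ell_\alpha})$. Both $J$ and $\log F_\alpha(e^{-\ell_\alpha})$ are continuous on the ray and tend to $0$ as $\zeta\to0$, so they are equal.
\end{proof}

On the sector between $\gamma_k$ and $\gamma_{k+1}$, let $\cL_\zeta:\Lambda\to\C$ be the linear map which takes the values $\ell_{\gamma_k}(\zeta)$ and $\ell_{\gamma_{k+1}}(\zeta)$ on this basis. Fix $\eta\in\Gamma$, and put
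\[
\Phi(\zeta)=\cL_\zeta(\eta)-\eta/\zeta-\bar\eta\zeta .
\]
This function is holomorphic on each closed sector. When $\zeta$ crosses $\R_+\gamma_k$ counterclockwise, it increases by $\IP{\gamma_k,\eta}J_k$. In every sector, Lemmas \ref{lem:WKB} and \ref{lem:ell} show that $\Phi=\Pi_\eta\zeta+O(\zeta^2)$ at $0$ and $\Phi=O(1/\zeta)$ at $\infty$. Apply Cauchy's theorem on each sector to $\Phi(\zeta')/(\zeta'-\zeta)$ and to $\Phi(\zeta')/\zeta'^2$, and add the results. We obtain
\begin{equation}\label{eq:cauchy}
\Phi(\zeta)=\sum_k\frac{\IP{\gamma_k,\eta}}{2\pi i}\int_{\R_+\gamma_k}\frac{J_k(\zeta')\,d\zeta'}{\zeta'-\zeta},\qquad
\Pi_\eta=\sum_k\frac{\IP{\gamma_k,\eta}}{2\pi i}\int_{\R_+\gamma_k}\frac{J_k(\zeta')\,d\zeta'}{\zeta'^2}.
\end{equation}

Take $R\ge|\eta|$. There is no jump on $\R_+\eta$, so the first formula holds on that ray, where $\cL_\zeta(\eta)=\ell_\eta(\zeta)$. Averaging the terms of $\gamma_k$ and $-\gamma_k$ replaces the kernel $1/(\zeta'-\zeta)$ by $\zeta/(\zeta'^2-\zeta^2)$. Now let $R\to\infty$. There are $O(R^2)$ rays, so by \eqref{eq:kernel} and Lemma \ref{lem:jump} the error made in replacing each $J_k$ by $\log F_{\gamma_k}$ tends to zero. This proves \eqref{eq:GMN}. The second formula in \eqref{eq:cauchy} gives, in the same way,
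\begin{equation}\label{eq:periods}
\Pi_\eta=\frac1{2\pi i}\sum_{\gamma\in\Gamma}\IP{\gamma,\eta}\frac{\bar\gamma}{|\gamma|}\int_{\R_+\gamma}e^{-\theta}\log F_\gamma(e^{-\ell_\gamma})\,d\theta .
\end{equation}

\subsection{Completion of the proof of Theorem \ref{thm:GMN}}\label{sec:picard}
Analyticity in $r$ follows from Lemma \ref{lem:psi}. For the last assertion, let
\[
M_*=\min\{n|\gamma|:b_{\gamma,n}\ne0\}\ge M .
\]
If all $b_{\gamma,n}$ vanish, there is nothing to prove. Otherwise fix $\Lambda$, and write the unknowns for the lattice $t\Lambda$ as $2t|\gamma|\cosh\theta+\upsilon_\gamma(\theta)$, with $\gamma\in\Gamma\subset\Lambda$. The kernel in \eqref{eq:GMN} does not depend on $t$, and we allow $t$ to be complex.

Consider the unit ball for the norm $\|\upsilon\|=\sup_{\gamma,\theta}|\upsilon_\gamma(\theta)|/|\gamma|$. For $\re t\geq1$, by \eqref{eq:kernel}, both the size and the Lipschitz constant of the integral term on this ball are at most
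\[
C\sum_{\gamma,n}n|b_{\gamma,n}||\gamma|^2\int_\R e^{-n|\gamma|(2\re t\cosh\theta-1)}\,d\theta\le Ce^{-2M_*\re t}.
\]
For $\re t$ large there is therefore a unique solution in the ball. It is the limit of the Picard iteration, it is holomorphic in $t$, and
\begin{equation}\label{eq:upsilon}
\|\upsilon\|\le Ce^{-2M_*\re t}.
\end{equation}
For large real $t$, the solution given by the holonomy has real part at least $\frac t2|\gamma|\cosh\theta$, by Lemma \ref{lem:growth}. Inserting this bound in \eqref{eq:GMN} shows that it lies in the ball. Hence the two solutions coincide. \qed

\section{The metric along a Hitchin section}

With $\ell_\gamma$ as in Theorem \ref{thm:GMN}, define
\[
\cW=\frac1{4\pi}\sum_{\gamma\in\Gamma}|\gamma|\int_{\R_+\gamma}\cosh\theta\,\log F_\gamma(e^{-\ell_\gamma})\,d\theta .
\]
This is real by Lemma \ref{lem:ell}, and it depends only on $r$ by rotational invariance.

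\begin{thm}\label{thm:metric}
At every point of $S$ with $r>r_0$, the restrictions of the two metrics to $S$ satisfy
\[
g_{L^2}=\bigl(1+\cW'(r)\bigr)\,\gsf .
\]
If the charges have the same sign, this holds for all $r>0$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:metric}}
Let $\mathcal N(r)=\int_\Sigma\cosh2\psi\,dx\,dy$, which is a multiple of $\|\varphi\|^2_{L^2}$. The theorem follows from two claims. The first is a form of Hitchin's observation \cite{Hit} that this norm is a moment map.

\medskip\noindent\textsc{Claim 1:} \emph{On $S$, $g_{L^2}=\mathcal N'(r)\,\gsf$.}

Both metrics are Hermitian and $S$ is a complex curve. It therefore suffices to compare them on the vector tangent to the ray $t\varphi$. By \cite[\S7.2]{FMSW}, its squared norm is
\[
2\int\IP{\varphi+[\dot\nu,\varphi],\varphi}_h ,
\]
where $\dot\nu$ is the unique bounded solution of the linearized equation for the harmonic metric. Here $\dot\nu=\frac12\dot\psi\sigma_3$, where $\dot\psi\in W^{2,s}$ is the derivative of $\psi$ in $t$ at $t=1$ on the fixed torus. The integrand is $2\cosh2\psi+2\dot\psi\sinh2\psi$ times the flat area form. The semiflat norm is given by the same formula with the limiting metric $\psi\equiv0$ \cite[\S7.3]{FMSW}. The ratio of the two is
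\[
\frac1r\int_\Sigma(\cosh2\psi+\dot\psi\sinh2\psi)=\frac1{2r}\frac d{dt}\Big|_{t=1}\mathcal N(t^2r)=\mathcal N'(r).
\]

\medskip\noindent\textsc{Claim 2:} \emph{For $r>r_0$, $\mathcal N=r+\frac\pi8\sum c_j^2+\cW$.}

Write $\Theta=\Pi'dw+\Pi''d\bar w+df$, where $f$ is single-valued on the punctured torus. Remove discs of radius $\rho$ about the $p_j$ and integrate $dw\wedge\Theta$ over the remainder. By Stokes' theorem, the contribution of $df$ is $-\sum_j\oint_{|w-p_j|=\rho}(w-p_j)\,df$. By \eqref{eq:psibounds}, $\frac12\psi_w^2=(c_j^2/8+o(1))(w-p_j)^{-2}$, and $\rho^2\cosh2\psi\to0$ on these circles. Letting $\rho\to0$ gives
\[
-2i\int_\Sigma(\cosh2\psi-1)=-2i\,r\Pi''-\frac{\pi i}4\sum c_j^2 .
\]
In particular $\Pi''$ is real. Insert $\IP{\gamma,\eta}=(\bar\gamma\eta-\gamma\bar\eta)/(2ir)$ in \eqref{eq:periods} and take the coefficient of $\bar\eta$. This gives
\[
r\Pi''=\frac1{4\pi}\sum_{\gamma\in\Gamma}|\gamma|\int_{\R_+\gamma}e^{-\theta}\log F_\gamma(e^{-\ell_\gamma})\,d\theta .
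\]
The logarithm is conjugated under $\theta\mapsto-\theta$, so the real part of the right side is $\cW$. \qed

\begin{rem}
The theorem determines the whole tensor $g_{L^2}$ at points of $S$. The involution $\varphi\mapsto-\varphi$ is an isometry of both metrics, fixes $S$, and acts by $-1$ on the tangent spaces to the fibers. So $S$ is orthogonal to the fibers for both. The two metrics share a holomorphic symplectic form, hence a volume form. Thus $g_{L^2}=(1+\cW')^{-1}\gsf$ in the fiber directions.
\end{rem}

\begin{rem}
The correction is not small for small $r$. If all $\alpha_j<\frac14$, then $S_\emptyset$ extends through a stable point over $B=0$, where $g_{L^2}$ is smooth. Since $\gsf$ is a multiple of $|dB|^2/|B|$, we have $\cW'(r)\to-1$ as $r\to0$.
\end{rem}

\subsection{The leading coefficient}

\begin{cor}\label{cor:leading}
For arbitrary weights, as $r\to\infty$ along $S$,
\begin{equation}\label{eq:first}
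\frac{g_{L^2}}{\gsf}-1=-\frac1{2\pi r}\sum_{\gamma\in\Gamma}\sum_{n\ge1}n\,b_{\gamma,n}|\gamma|^2K_0(2n|\gamma|)+O(e^{-4M_*}).
\end{equation}
Suppose that $\pm\gamma_0$ are the only shortest vectors of $\Lambda$, and let $\tau$ be the modulus of $\Sigma$ in the standard fundamental domain. Then for some $\kappa_1>1$,
\[
\frac{g_{L^2}}{\gsf}-1=-\frac{A_{\gamma_0}}{\pi\im\tau}\,K_0\Bigl(2\sqrt{r/\im\tau}\Bigr)+O(e^{-2\kappa_1M}).
\]
\end{cor}

\begin{proof}
Use the notation of \S\ref{sec:picard}. The formula for $\cW(t^2r)$ extends holomorphically to large $\re t$. By \eqref{eq:upsilon} and the estimate preceding it,
\[
\cW(t^2r)=\frac t{2\pi}\sum_{\gamma,n}b_{\gamma,n}|\gamma|K_1(2nt|\gamma|)+O\bigl(|t|e^{-4M_*\re t}\bigr).
\]
Cauchy's estimate on discs of radius $1$ gives the same bound for the derivative of the remainder. Now \eqref{eq:first} follows from Theorem \ref{thm:metric} and $(sK_1(s))'=-sK_0(s)$. For the second formula, use $b_{\gamma_0,1}=A_{\gamma_0}$ and $M^2=r/\im\tau$.
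\end{proof}

Conjecture 8.5 of \cite{FMSW} has this leading term on $S_\emptyset$, with $8$ in place of
\[
A_{\gamma_0}=4(\cos2\pi\alpha_i\cos2\pi\alpha_j+\cos2\pi\alpha_k\cos2\pi\alpha_l).
\]
Since $|A_{\gamma_0}|<8$, that conjecture is not correct for any weight vector in $(0,\frac12)^4$, although its coefficient is the limit as all $\alpha_j\to0$. On the hypersurface $A_{\gamma_0}=0$, the decay along the section is strictly faster than the predicted rate $e^{-2M}$.

\section{Breakdown of the integral equation}

We finish by showing that the sign hypothesis cannot simply be dropped, and that the equation does not hold on all of $\cM'$.

\begin{thm}\label{thm:fail}
Fix $p_0$ and $\alpha_*\in(0,\frac12)$ with $\alpha_*\ne\frac14$, and let all four weights be sufficiently close to $\alpha_*$. Then \eqref{eq:GMN} holds at every point of $S_\emptyset$. Each of the other three Hitchin sections contains points at which $x_\gamma(\gamma/|\gamma|)\in(-2,2)$ for some $\gamma\in\Gamma$, and the equation does not hold at these points.
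\end{thm}

\begin{proof}
The first assertion is part of Theorem \ref{thm:GMN}. For the second, suppose first that all weights equal $\alpha_*$. On any other section two charges equal $c=1-4\alpha_*$ and two equal $-c$. Choose $\gamma$ so that it pairs the equal charges, and rotate so that $\gamma>0$. We work on a fixed torus and let $t\to0$.

The charges sum to zero. Comparing the minimizer $v$ of \eqref{eq:functional} with the zero function gives
\[
\int_\Sigma|\nabla v|^2+t^2e^{2|\psi|}\le Ct^2 .
\]
So there is a horizontal line missing $P$ on which $\int_0^\gamma(|\nabla v|+te^{|\psi|})\,dx\le Ct$. Along this line $\nabla_1$ differs by $O(t)$ in $L^1$ from the unitary connection $d-\frac i2G_y\sigma_3\,dx$. The flux $\int_0^\gamma G_y\,dx$ is constant between consecutive rows of $P$. Across a row it jumps by $\pm4\pi c$, and it changes sign because $G$ is even. Hence it equals $\pm2\pi c$, and
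\[
x_\gamma(1)=2\cos\pi c+O(t).
\]
Since $0<|c|<1$, this real number lies in $(-2,2)$ for small $t$. Fix such a $t$. By Lemma \ref{lem:psi}, the same is true for nearby weights. Finally, $2\cosh\ell\notin[-2,2]$ whenever $\re\ell>0$.
\end{proof}

\begin{rem}
The sign hypothesis is sufficient but not necessary. Suppose that two charge vectors give the same functions $F_\gamma$. By \S\ref{sec:picard} they have the same traces on the rays for large $r$. By analyticity they have the same traces for all $r$ and $\zeta$, and hence the same $r_0$. The Okamoto-type reflection
\[
c\mapsto c-\tfrac12(c_1-c_2-c_3+c_4)(1,-1,-1,1)
\]
preserves every $F_\gamma$. It sends $\frac1{20}(4,4,4,-2)$ to $\frac1{20}(7,1,1,1)$, so $r_0=0$ for the former vector and for all nearby ones. We do not know whether every weight vector admits a Hitchin section with $r_0=0$.
\end{rem}

\end{document}
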